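\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\pb}{\overline{\mathfrak p}}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\Ht}{\widetilde H^1}
\newcommand{\Hc}{H^1_{\mathrm{cusp}}}
\newcommand{\Lb}{\overline\Lambda}
\newcommand{\Gb}{\overline G}
\newcommand{\ub}{\overline u}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Sharp Bounds for Automorphic Forms of Cohomological Type in Congruence Towers}
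\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the congruence tower of an arithmetic hyperbolic 3-manifold at a prime of degree one, nonzero cuspidal cohomology has dimension between $V^{1/3}$ and $V^{2/3}$ up to constants, where $V$ is the volume. Calegari and Emerton asked whether the lower bound is ever the true rate of growth. We show that it is, for a subgroup of index 6 in the Bianchi group of $\Q(\sqrt{-7})$. We also give infinitely many congruence towers of closed manifolds whose cohomology stabilises in every weight. For an arbitrary tower of degree one, we show that any improvement on the exponent $2/3$ forces the exponent $1/3$, and that the Hecke fields have bounded degree over $\Q(\mu_{p^\infty})$.
\end{abstract}

\section{Introduction}

Let $F$ be a number field with one complex place, $A/F$ a quaternion algebra ramified at all real places, and $\Gamma\subset A^1(F)$ a congruence subgroup, so that $\Gamma$ is a lattice in $SL(2,\C)$. Let $\rho$ be an irreducible algebraic representation of $\mathrm{Res}_{F/\Q}A^1$, such as $E_d=\Sym^d\otimes\overline{\Sym}^d$. The kernel $\Hc(\Gamma,\rho)$ of restriction to the cusps counts cusp forms whose archimedean component is tempered but not square integrable. There is no formula for its dimension, and one asks instead how it grows with the weight or the level.

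In the weight aspect, Marshall \cite{M} obtained the first power saving by relating the problem to mod $p$ cohomology in congruence towers. After an improvement by Hu \cite{Hu}, the correct exponent for imaginary quadratic $F$ was found by Fu \cite{Fu}.

Less is known in the level aspect, even for the simplest towers. Let $\p$ be a prime with $F_\p=\Q_p$ at which $A$ splits, and suppose that the level of $\Gamma$ is prime to $\p$. The index $V$ of $\Gamma(\p^k)$ in $\Gamma$ is then of order $p^{3k}$. Calegari and Emerton \cite[Theorem 3.4 and Remark 3.5]{CE1} proved that
\begin{equation}
\label{CE}
\dim H^1(\Gamma(\p^k),\rho)\ll p^{2k}\asymp V^{2/3}.
\end{equation}
Once the tower contains a cusp form, its oldforms give $\dim\Hc(\Gamma(\p^k),\rho)\gg p^k\asymp V^{1/3}$. In \cite[Example/Question 3.6]{CE1} they ask whether there is a Bianchi group for which this lower bound is the true rate of growth. To our knowledge, the growth of cuspidal cohomology in such a tower has been determined only when it vanishes. Examples of this are due to Calegari and Dunfield \cite{CD} and Boston and Ellenberg \cite{BE}, and a further criterion is given in \cite{M}.

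We shall answer the question affirmatively, and prove two related results. The first is a finiteness theorem for supercuspidal forms in all weights. The second shows that in any tower as above, improving (\ref{CE}) at all is equivalent to proving that the tower contains finitely many automorphic representations.

\subsection{Sharp Growth Rates}

Let $F=\Q(\sqrt{-7})$ and $\varpi=(1+\sqrt{-7})/2$. The ring of integers is $\OO=\Z[\varpi]$, and $2$ is the product of the primes $\p=(\varpi)$ and $\pb=(\overline\varpi)$. Put $\Lambda=SL(2,\OO)$.

\begin{theorem}
\label{main}
Let $\Gamma\subset\Lambda$ be the subgroup of matrices $\mat abcd$ with $c\equiv 2b\pmod{\pb^2}$. Then for $k\ge2$,
\begin{equation*}
\dim\Hc(\Gamma(\p^k),\C)\asymp 2^k\asymp V^{1/3}.
\end{equation*}
\end{theorem}

The mod 2 cohomology of this tower has dimension $\gg V^{2/3}$, so it is not of the analytic type in the classification of \cite{CE2}. Theorem \ref{main} therefore cannot be proved by counting mod 2 classes. We use their structure instead. Modulo 2 every cusp form is detected on the boundary, and this severely restricts its local component at $\p$.

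Part of the argument works in every weight. Write $G=SL(2,\Z_p)$, and $G_k$ for its principal congruence subgroup of level $p^k$. The \emph{level} of an irreducible smooth representation $\tau$ of $SL(2,\Q_p)$ is the least $n\ge1$ with $\tau^{G_n}\ne0$.

\begin{theorem}
\label{sc}
Let $d,l\ge0$ and $r=(d+1)^2|\Lambda:\Lambda(\pb^l)|$. If a supercuspidal representation of $SL(2,F_\p)$ of level $n$ occurs in $\varinjlim_kH^1(\Lambda(\p^k\pb^l),E_d)$, then $2^n\le(96r)^2$. In particular, this space has finitely many supercuspidal constituents.
\end{theorem}

For compact quotients this gives a complete finiteness statement.

\begin{cor}
\label{compact}
Let $D/\Q(\sqrt{-7})$ be the quaternion algebra ramified at $\p$ and $\pb$, and let $\Lambda_D$ be the group of norm one elements of a maximal order. For all $d,l\ge0$, the dimension of $H^1(\Lambda_D(\p^k\pb^l),E_d)$ is independent of $k$ for $k$ large.
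\end{cor}

\subsection{General Towers of Degree One}

Return to arbitrary $F,\Gamma,\rho$ and $\p$ as in (\ref{CE}), and let $E\subset\C$ be a number field over which $\rho$ is defined. The space $\HH=\varinjlim_k\Hc(\Gamma(\p^k),\rho)$ carries commuting actions of $SL(2,\Q_p)$ and the Hecke operators at good primes, all defined over $E$, and $\HH^{G_k}=\Hc(\Gamma(\p^k),\rho)$. It is a direct sum of spaces $\lambda\otimes\tau$, where $\lambda$ is a system of Hecke eigenvalues and $\tau$ is irreducible and infinite dimensional. Let $\mathcal P_n$ be the set of pairs $(\lambda,\tau)$ which occur with $\tau$ of level $n$.

\begin{theorem}
\label{gap}
There is a constant $C$ such that every $\mathcal P_n$ has at most $C$ orbits under $\Aut(\C/E)$, and the values of every $\lambda$ generate an extension of $\Q(\mu_{p^\infty})$ of degree at most $C$. Moreover, exactly one of the following holds.
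\begin{enumerate}
\item[(a)] $\HH=0$.
\item[(b)] $\HH$ is nonzero of finite length, and $\dim\Hc(\Gamma(\p^k),\rho)\asymp p^k$ for large $k$.
\item[(c)] $\HH$ has infinite length, and $\dim\Hc(\Gamma(\p^k),\rho)\gg p^{2k}$ for infinitely many $k$.
\end{enumerate}
\end{theorem}

Hida \cite{Hi2} has proposed that Hecke fields of bounded degree over $\Q(\mu_{p^\infty})$ characterise families with complex multiplication, and we expect that case (c) never occurs. We are unable to prove this in general. Even over $\Q(\sqrt{-7})$, we exclude infinitely many principal series only in the setting of Theorem \ref{main}.

Section \ref{sec2} collects facts about representations of $SL(2,\Q_p)$ and proves Theorem \ref{gap}. In section \ref{sec3} we show that the mod 2 cohomology of the tower over $\Q(\sqrt{-7})$ is detected at the cusps. We deduce Theorem \ref{sc} and Corollary \ref{compact} in section \ref{sec4}, and Theorem \ref{main} in section \ref{sec5}.

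\section{Towers of Degree One}
\label{sec2}

In this section $p$ is any prime. Throughout the paper we write $u(x)=\mat1x01$ and $\ub(x)=\mat10x1$.

\subsection{Representations of $SL(2,\Q_p)$}

Every infinite dimensional irreducible $\tau$ is a constituent of the restriction of an irreducible representation $\pi$ of $GL(2,\Q_p)$, which is unique up to twist. The finitely many constituents are permuted transitively by $GL(2,\Q_p)$ \cite{LL}. Suppose that $\pi$ and its central character have conductors $p^f$ and $p^a$, and put $m=\max(\lceil f/2\rceil,a)$. A diagonal translate of the newvector is fixed by $G_m$. Any two constituents are conjugate by an element of $GL(2,\Z_p)$ or $\diag(p,1)GL(2,\Z_p)$, so the level $n$ of $\tau$ satisfies
\begin{equation}
\label{level}
n\le\max(\lceil f/2\rceil,a)+1.
\end{equation}
In the same way, Casselman's description \cite{Ca} of $\pi|_{GL(2,\Z_p)}$ gives $\dim\tau^{G_k}\asymp_\tau p^k$ for $k\ge n$.

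\begin{lemma}
\label{local}
Let $\tau$ be infinite dimensional of level $n$.
\begin{enumerate}
\item[(a)] $\dim\tau^{G_n}\gg_p p^n$.
\item[(b)] There is a constant $e=e(p)$ such that, if $n\ge e$, every $\sigma\in\Aut(\C)$ with ${}^\sigma\tau\simeq\tau$ acts on $\mu_{p^{n-e}}$ by $\pm1$.
\item[(c)] If $\tau$ is supercuspidal, every eigenvalue of $u(1)$ on $\tau^{G_n}$ has order at least $p^{n-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $n\ge2$. The group $G_{n-1}/G_n$ is generated by the conjugates of $u(p^{n-1})$, so $u(1)$ has an eigenvalue $\zeta$ of order $p^n$ on $\tau^{G_n}$. Conjugating by the torus shows that $\zeta^{x^2}$ is an eigenvalue for every $x\in\Z_p^\times$.

(b) Twist $\pi$ so that $a$ is bounded. The primitive Langlands parameters form finitely many classes up to twist, and may be ignored. For the others there is a field $L$ of degree at most 2 over $\Q_p$ on whose inertia group the parameter is $\chi\oplus\chi'$, for characters $\chi,\chi'$ of $\OO_L^\times$. Let $q$ be the $p$-part of the order of $\theta=\chi/\chi'$. Since $\chi\chi'$ has bounded order, $\chi$ and $\chi'$ have order $\ll q$, and so are trivial on $1+p^j\OO_L$ for some $p^j\ll q$. The conductor formula gives $p^f\ll q^2$, and hence $p^n\ll q$ by (\ref{level}).

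If ${}^\sigma\tau\simeq\tau$ then ${}^\sigma\pi$ is a twist of $\pi$. The local Langlands correspondence commutes with $\sigma$ up to an unramified twist \cite{He}, so $\sigma\circ\theta=\theta^{\pm1}$. Therefore $\sigma$ acts on $\mu_q$ by $\pm1$.

(c) Choose $\pi$ with $f$ minimal among its twists. Its parameter is irreducible, so $a\le f/2$ and (\ref{level}) gives $f\ge2n-3$. Consider the Kirillov model for an additive character $\psi$ of conductor $\Z_p$, in which $u(b)$ acts as multiplication by $\psi(bx)$. It has a basis of functions $\xi_{\mu,j}$, supported on $p^j\Z_p^\times$ and transforming by a character $\mu$ of $\Z_p^\times$. The Weyl element permutes this basis up to scalars, and takes $\xi_{\mu,j}$ to a function supported in valuation $-j-f'$, where $f'\ge f$ is the conductor exponent of a twist of $\pi$ \cite[37.3]{BH}.

If $v\in\tau^{G_n}$, then $v$ and its Weyl translate are both supported on $p^{-n}\Z_p$. Every $\xi_{\mu,j}$ appearing in $v$ therefore has $j\le n-f\le3-n$. So $\psi(x)$ has order at least $p^{n-3}$ on the support of $v$.
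\end{proof}

\subsection{Proof of Theorem \ref{gap}}

By Lemma \ref{local}(a) and (\ref{CE}),
\begin{equation}
\label{count}
p^n|\mathcal P_n|\ll\dim\HH^{G_n}\ll p^{2n}.
\end{equation}
For $n\ge e$, let $\Sigma_n\subset\Aut(\C/E)$ be the normal subgroup acting by $\pm1$ on $\mu_{p^{n-e}}$. Its index is $\gg p^n$, and by Lemma \ref{local}(b) it contains the stabiliser of every element of $\mathcal P_n$. Each orbit of $\Aut(\C/E)$ in $\mathcal P_n$ is thus a union of $\gg p^n$ orbits of $\Sigma_n$ of equal size. It follows from (\ref{count}) that the number of orbits of $\Aut(\C/E)$ and the size of the orbits of $\Sigma_n$ are both bounded. As $\Sigma_n$ contains $\Aut(\C/E(\mu_{p^\infty}))$, this proves the first assertion.

If $\mathcal P_n$ is nonempty then $|\mathcal P_n|\gg p^n$, and $\dim\HH^{G_n}\gg p^{2n}$ by (\ref{count}). If this happens for infinitely many $n$ we are in case (c). Otherwise $\HH$ has finite length, and each constituent contributes $\asymp p^k$ to $\dim\HH^{G_k}$. \qed

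\section{Cohomology Modulo 2}
\label{sec3}

From now on $F=\Q(\sqrt{-7})$ and $p=2$. We identify $\OO_\p$ with $\Z_2$, and fix an isomorphism $\C\simeq\overline\Q_2$ compatible with this. A bar over a group denotes its image modulo $\pm1$. Put $s=\mat0{-1}10$, $t_1=u(\varpi)$, $t_2=u(\overline\varpi)$ and $t=t_1t_2=u(1)$. By Swan \cite{Sw},
\begin{equation}
\label{pres}
\Lb=\langle\, s,t_1,t_2\mid s^2,\ [t_1,t_2],\ (st)^3,\ (st_1st_2)^2\,\rangle.
\end{equation}
Let $\kappa\in\Z_2^\times$ be the image of $\overline\varpi$ in $\OO_\p$. Since $(3-\varpi)(3-\overline\varpi)=8$, the element $\kappa-3$ has valuation 3.

Let $S$ and $\overline S$ be the standard representation of $SL(2,\F_2)$, viewed as a $\Lb$-module by reduction at $\p$ and $\pb$ respectively. For a $\Lb$-module $X$, let
\begin{equation*}
\Ht(\Lb,X)=\varinjlim_kH^1(\Lb(\p^k),X),
\end{equation*}
which is a smooth representation of $\Gb$. If $X$ is a finite 2-group on which $u(\OO)$ acts through a 2-group, restriction to the subgroups $u(\p^k)$ gives a map
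\begin{equation*}
\ell:\Ht(\Lb,X)\longrightarrow\varinjlim_kH^1(\p^k,X)=H^1(\OO_{\pb},X).
\end{equation*}
Here we use $\OO\otimes\Z_2=\OO_\p\times\OO_{\pb}$. For $X=\F_2$ or $\overline S$ the target is one dimensional over $\F_2$, so $\ell$ is a functional invariant under $u(\Z_2)$.

\begin{prop}
\label{boundary}
Let $X=\F_2$ or $\overline S$. If $h\in\Ht(\Lb,X)$ and $\ell(gh)=0$ for all $g\in\Gb$, then $h=0$.
\end{prop}

\subsection{Trivial Coefficients}

In the spirit of \cite{BE}, we identify a pro-2 group with a 2-adic analytic one. The group in question is a 2-adic Dehn filling of $\Lb(\p)$.

Let $P$ be the pro-2 completion of $\Lb(\p)$ and $N$ the kernel of $P\to\Gb_1$, so that $\Ht(\Lb,\F_2)=\mathrm{Hom}(N,\F_2)$. The element $t^2t_1^{-\kappa}$ of $P$ lies in the image of $\OO_{\pb}$, so it belongs to $N$ and is killed by any $h$ with $\ell(h)=0$. Let $Q$ be the quotient of $P$ by the closed normal subgroup generated by its $\Lb$-conjugates. We must show that the kernel $N'$ of $Q\to\Gb_1$ is trivial.

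As $\Lb$ is generated by $PSL(2,\Z)$ and $t_1\in\Lb(\p)$, the group $\Lb(\p)$ is generated by the $\Lb$-conjugates of $t_1$ and $t^2$. Both elements commute with $t$, so the images of their conjugates in $Q^{\mathrm{ab}}$ may be written as $x_i$ and $\kappa x_i$ with $i\in\mathbb P^1(\F_2)$. The last relation in (\ref{pres}) reads
\begin{equation*}
(st_1s)\,t_1^{-1}\cdot t(st_1s)t^{-1}\cdot t_1^{-1}\cdot t^2=1.
\end{equation*}
It gives $x_0+x_1+(\kappa-2)x_\infty=0$, together with the two conjugate relations. The determinant of this system is $\kappa(\kappa-3)^2$, so $|Q^{\mathrm{ab}}|\le64$.

The group $G_1/{\pm G_4}$ has order 256 and is generated by $u(2)$ and $\ub(2)$. Their commutator $\mat{21}{-8}8{-3}$ is congruent to the scalar 5 modulo 8, so modulo 16 it is central in $G_1$ and has order 4. Hence $|\Gb_1^{\mathrm{ab}}|\ge64$, and $Q^{\mathrm{ab}}\to\Gb_1^{\mathrm{ab}}$ is an isomorphism.

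No element of $G_1$ has trace zero, so $\Gb_1$ is torsion free. It is therefore an orientable Poincar\'e duality group of dimension 3 \cite{La,Se}, and $H_2(\Gb_1,\Z_2)\simeq H^1(\Gb_1,\Z_2)=0$. The exact sequence
\begin{equation*}
H_2(\Gb_1,\Z_2)\longrightarrow N'/[N',Q]\longrightarrow Q^{\mathrm{ab}}\longrightarrow\Gb_1^{\mathrm{ab}}
\end{equation*}
now gives $N'=[N',Q]$. Since $Q$ is a pro-2 group, $N'=1$.

\subsection{Coefficients in $\overline S$}

The classes $h$ in the proposition form a smooth representation of $\Gb$. If this is nonzero it contains $\F_2$ or $S$, both of which are self-dual. Let $Y=\overline S$ or $S\otimes\overline S$ accordingly. As $Y$ has no invariants under any $\Lb(\p^k)$, we have $H^1(\Lb,Y)=\Ht(\Lb,Y)^{\Gb}$, and we obtain a nonzero class in $H^1(\Lb,Y)$ killed by $\ell$.

Represent this class by a cocycle $f$ whose continuous extension to $u(\OO\otimes\Z_2)$ vanishes on $\OO_{\pb}$. Then $f|_{u(\OO)}$ is inflated from $\OO_\p$, takes values in $Y^{t_1}$, and is determined by $f(t)$. We may still change $f$ by the coboundary of an element of $Y^{t_1}$, and shall use this to make $f=0$. Note that $f(s)\in Y^s$.

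Suppose $Y=\overline S$, so that $Y^{t_1}=\F_2e$ for the first basis vector $e$. Then $f(t_1)=0$ and $f(t_2)=\theta e$ with $\theta\in\F_2$. As $Y^s$ is spanned by $se-e$, we may assume $f(s)=0$. The element $st_1st_2$ acts as $sts$, so the last relation in (\ref{pres}) gives $\theta(e+sts\,e)=0$. Hence $\theta=0$.

Suppose $Y=S\otimes\overline S$. Identify it with $M_2(\F_2)$, on which $\gamma$ acts by $m\mapsto\gamma_\p m\gamma_{\pb}^{-1}$. Then $Y^{t_1}$ is spanned by the matrix units $e_{12}$ and $e_{22}$, and $Y^s$ by $1$ and $e_{12}+e_{21}$. The coboundary of $e_{22}$ takes the value $e_{12}$ at $t$. That of $e_{12}$ vanishes at $t$ and takes the value $e_{12}+e_{21}$ at $s$. We may therefore assume that $f(t)=\theta e_{22}$ and $f(s)=\theta'\cdot1$, so that $f(st)=\theta'+\theta e_{11}$. By the relation $(st)^3=1$, a sum of three conjugates of this matrix is zero. Taking traces gives $\theta=0$, and then $\theta'=0$. This completes the proof of Proposition \ref{boundary}. \qed

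\section{Supercuspidal Forms}
\label{sec4}

We write $\nu$ for the valuation on $\overline\Q_2$ with $\nu(2)=1$, and $R$ for the ring of integers of a sufficiently large finite extension of $\Q_2$. The idea of this section is that a supercuspidal representation of large level has a lattice with almost no unipotent invariants modulo 2. By Proposition \ref{boundary}, it then has almost no cohomology modulo 2.

\subsection{Proof of Theorem \ref{sc}}

Let $W=E_d\otimes\Q_2[\Lambda/\Lambda(\pb^l)]$. This is a continuous representation of $SL(2,\OO\otimes\Z_2)$ of dimension $r$ over $\Q_2$. Let $c$ be the least integer with $2^c>48r$. Let $\tau$ be supercuspidal of level $n\ge2c+1$, and $\sigma$ the dual of $\tau^{G_n}$. It suffices to show that $H^1(\Lambda,W\otimes\sigma)=0$. We may replace $W$ by the summand on which $-1$ acts as it does on $\sigma$, and $\Lambda$ by $\Lb$.

The group $H=G_{n-c}$ is normal in $G$, and $H/G_{n+1}$ is abelian. Take any $G$-stable $R$-lattice in $\sigma$, and let $\sigma^\circ$ be the direct sum of its intersections with the eigenspaces of $H$. This is again $G$-stable. Put $g_0=u(2^{n-c})\in H$ and $\eta=\zeta-1$, where $\zeta$ is a root of unity of order $2^{c-3}$, so that $\nu(\eta)=2^{4-c}$. By Lemma \ref{local}(c), $g_0-1$ acts on each summand of $\sigma^\circ$ as a scalar dividing $\eta$.

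\begin{lemma}
\label{small}
Let $X\in\{\F_2,\overline S\}$, $X'\in\{\F_2,S\}$ and $Y=X'\otimes\sigma^\circ/2\sigma^\circ$. Then $\eta^3$ kills $H^1(\Lb,X\otimes Y)$.
\end{lemma}

\begin{proof}
We have an exact sequence
\begin{equation*}
0\longrightarrow H^1(\Gb,X^{\Lb(\p)}\otimes Y)\longrightarrow H^1(\Lb,X\otimes Y)\longrightarrow\big(\Ht(\Lb,X)\otimes Y\big)^{\Gb}.
\end{equation*}
By Proposition \ref{boundary}, $\ell\otimes1$ embeds the last term in $Y^{g_0}$, which is killed by $\eta$.

The first term is zero or a submodule of $H^1(G,Y)$. By inflation and restriction, it is enough to show that $\eta$ kills $Y^H$ and $H^1(H,Y)$. The first of these lies in $Y^{g_0}$. A cocycle $H\to Y$ restricts to a homomorphism on $G_n$, so it vanishes on $G_{n+1}$, whose elements are squares in $G_n$. Thus $H^1(H,Y)=H^1(H/G_{n+1},Y)$. As $g_0$ is central in $H/G_{n+1}$, this group is killed by $g_0-1$, and hence by $\eta$.
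\end{proof}

Choose a stable lattice $W^\circ\subset W$. Its reduction has at most $r$ composition factors, each of the form $X\otimes X'$. The finitely generated $R$-module $M=H^1(\Lb,W^\circ\otimes\sigma^\circ)$ satisfies $M/2M\subset H^1(\Lb,W^\circ\otimes\sigma^\circ/2\sigma^\circ)$, so $\eta^{3r}$ kills $M/2M$ by Lemma \ref{small}. Since $\nu(\eta^{3r})=48r/2^c<1$, the module $M$ has no free summand. \qed

\subsection{Proof of Corollary \ref{compact}}

Any automorphic representation of $D^1$ contributing to $H^1(\Lambda_D(\p^k\pb^l),E_d)$ occurs in the restriction of an infinite dimensional automorphic representation $\pi'$ of $D^\times$ \cite{LL}. Let $\pi$ be its Jacquet--Langlands transfer to $GL(2)$. There are finitely many possibilities for $\pi'_{\pb}$ up to twist. So for some $l'$ depending only on $l$, and some $k'$, the representation $\pi$ has a vector fixed by the principal congruence subgroup of level $\p^{k'}\pb^{l'}$ in $SL(2,\widehat\OO)$.

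This subgroup is normal in $GL(2,\widehat\OO)$ and $F$ has class number one, so the vector may be chosen to have nonzero restriction to $SL(2,\mathbb A_F)$. Hence a constituent of $\pi_\p$ occurs in $\varinjlim_kH^1(\Lambda(\p^k\pb^{l'}),E_d)$. As $\pi_\p$ is special or supercuspidal, Theorem \ref{sc} leaves finitely many possibilities for it up to twist. The same is then true of the finite dimensional representation $\pi'_\p$. A fixed open subgroup of $D^1(F_\p)$ therefore acts trivially on the cohomology of the whole tower, which proves the corollary. \qed

\section{Proof of Theorem \ref{main}}
\label{sec5}

Let $\widetilde G\subset GL(2,\Q_2)$ be the group of matrices with determinant in $\varpi^\Z$, and $\Delta$ its dense subgroup of matrices in $GL(2,\OO[1/\varpi])$ which are upper triangular modulo $\pb$. Put $\Delta_k=\Delta\cap G_k$ and $\delta=\diag(\varpi,1)$. Define a character of $\Delta$ by
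\begin{equation*}
\epsilon\mat abcd=(-1)^{b+c/2},
\end{equation*}
where the exponent is reduced modulo $\pb$. Then $\Gamma(\p^k)$ is the kernel of $\epsilon$ on $\Delta_k$. For a $\Delta$-module $X$, the space $\Ht(\Delta,X)=\varinjlim_kH^1(\Delta_k,X)$ is a smooth representation of $\widetilde G$. We shall show that the principal series of large level in $\Ht(\Delta,\C(\epsilon))$ are ordinary, and then that finitely many are ordinary.

\subsection{Restriction to the Cusps}

The group $\Delta_0$ has two cusps, $\infty$ and $0$. They give two functionals on $\Ht(\Delta,\F_2)$,
\begin{equation*}
\ell_\infty(h)=h(u(\varpi^j)),\qquad\ell_0(h)=h(\ub(\overline\varpi\varpi^j)),
\end{equation*}
which are independent of $j$ for large $j$ because $\varpi^j-\varpi^{j+1}=2\varpi^{j-1}$. Both $\ell_\infty$ and $\ell_0\circ s$ are invariant under $u(\Q_2)$, $\delta$ and the scalars $\pm\varpi$. These elements generate the stabiliser in $\widetilde G$ of the row vector $(0,1)$ in $(\Q_2^2\setminus0)/{\pm\varpi^\Z}$. If $\mathcal C$ is the disjoint union of two copies of this space, Frobenius reciprocity gives a $\widetilde G$-map
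\begin{equation}
\label{embed}
\Ht(\Delta,\F_2)\longrightarrow C(\mathcal C,\F_2),
\end{equation}
where $\widetilde G$ acts on functions by $(g\phi)(x)=\phi(xg)$.

The map (\ref{embed}) is injective. Indeed, a class in its kernel dies on the unipotent subgroup at every cusp as $k\to\infty$. Since $\mathrm{Ind}_{\Delta_0}^\Lambda\F_2=\F_2\oplus\overline S$, it is zero by Shapiro's lemma and Proposition \ref{boundary}.

We have $\ell_\infty(\epsilon)=\ell_0(\epsilon)=1$, viewing $\epsilon$ as a class with values in $\F_2$. So (\ref{embed}) takes $\epsilon$ to the constant function 1, and $\epsilon$ is nontrivial on the unipotent subgroup at every cusp of every $\Delta_k$.

\begin{lemma}
\label{cuspidal}
The representation $\HH=\varinjlim_k\Hc(\Gamma(\p^k),\C)$ is equal to $\Ht(\Delta,\C(\epsilon))$.
\end{lemma}

\begin{proof}
We have $H^1(\Gamma(\p^k),\C)=H^1(\Delta_k,\C)\oplus H^1(\Delta_k,\C(\epsilon))$. The second summand is cuspidal, as the cusps have no cohomology with coefficients in $\C(\epsilon)$.

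Let $h:\Delta_k\to\Z$ be a nonzero homomorphism killing all unipotents, and write $h(\Delta_j)=m_j\Z$. If $\nu(m_j)$ were unbounded, $h$ would extend continuously to $G_k\to\Z_2$, which is impossible. So $\nu(m_j)$ stabilises, and for large $j$ the reduction of $h/m_j$ is a nonzero element of the kernel of (\ref{embed}). This is a contradiction.
\end{proof}

Let $L$ be the quotient of $\Ht(\Delta,\Z_2(\epsilon))$ by its torsion subgroup. The torsion subgroup has order 2, and its generator reduces to $\epsilon$ modulo 2. As no $\Delta_k$ has invariants in $\Z_2(\epsilon)$, we have $\Ht(\Delta,\Z_2(\epsilon))^{G_k}=H^1(\Delta_k,\Z_2(\epsilon))$. Hence each $L^{G_k}$ is finitely generated, and $L$ is a $\widetilde G$-stable lattice in $\HH$. From (\ref{embed}) we obtain a $\widetilde G$-equivariant injection
\begin{equation}
\label{embed2}
L\otimes R/2\hookrightarrow C(\mathcal C,R/2)/\{\text{constants}\}.
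\end{equation}

\subsection{Principal Series are Ordinary}

Let $\chi$ be a character of $\Z_2^\times$ of conductor $2^n$, where $n\ge7$. Let $G_0(2^n)\subset G$ be the group of matrices which are upper triangular modulo $2^n$. We regard $\chi$ as a character of this group through the top left entry, and let $\HH_\chi$ be the corresponding eigenspace in $\HH$. It is preserved by the Hecke operators
\begin{equation*}
U=\sum_{i=0,1}u(i)\delta,\qquad U'=\sum_{i=0,1}\ub(2^ni)\delta^{-1}.
\end{equation*}
These satisfy the familiar relation $U'U=2$ on $\HH_\chi$. To see this, write $U'U=\sum_{i,j}\ub(2^ni)u(j/\varpi)$. The two terms with $j=1$ cancel, because $u(-1/\varpi)\ub(2^n)u(1/\varpi)$ is an element of $G_0(2^n)$ on which $\chi=-1$.

\begin{prop}
\label{ordinary}
If $\HH_\chi\ne0$, then $U$ has a 2-adic unit eigenvalue on $\HH_\chi$ or on $\HH_{\chi^{-1}}$.
\end{prop}

\begin{proof}
Choose $v\in\HH_\chi$, primitive in $L\otimes R$, with $Uv=\alpha v$. Then $U'v=\beta v$, where $\alpha,\beta\in R$ and $\alpha\beta=2$. The element $\mat0{-1}{\varpi^n}0$ of $\widetilde G$ exchanges $\chi$ with $\chi^{-1}$ and $U$ with $U'$, so we may assume that $\nu(\alpha)\le1/2$. Suppose that $\alpha$ is not a unit.

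We first remove the ambiguity by constants in (\ref{embed2}). Let $\phi:\mathcal C\to R/2$ represent the image of $v$. It is nonconstant modulo the maximal ideal. For $g\in G_0(2^n)$ we have $g\phi=\chi(g)\phi+c_g$ with $c_g$ constant. Upper and lower unipotent elements have fixed points in $\mathcal C$, so $c_g=0$ for these. Put $z=\diag(5,5^{-1})$ and $\eta=\chi(5)-1$. For diagonal $g$, the relation $gz=zg$ gives $\eta c_g=(\chi(g)-1)c_z$.

It follows that $\phi'=\eta\phi+c_z$ transforms by $\chi$ under all of $G_0(2^n)$. The constants $U\phi'-\alpha\phi'$ and $U'\phi'-\beta\phi'$ also transform by $\chi$, so they are killed by $\eta$. Therefore $\psi=\eta\phi'$ satisfies
\begin{equation*}
g\psi=\chi(g)\psi\quad(g\in G_0(2^n)),\qquad U\psi=\alpha\psi,\qquad U'\psi=\beta\psi.
\end{equation*}
Since $\psi-\eta^2\phi$ is constant and $\nu(\eta^2)=2^{4-n}<1/4$, some value of $\psi$ has valuation less than $1/4$. We shall contradict this. On either copy of $(\Q_2^2\setminus0)/{\pm\varpi^\Z}$ we have
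\begin{align}
\alpha\psi(x,y)&=\psi(\varpi x,y)+\psi(\varpi x,x+y),\label{U}\\
\beta\psi(x,y)&=\psi(x/\varpi,y)+\psi((x+2^ny)/\varpi,y).\label{U'}
\end{align}
Every point is represented by a primitive vector $(x,y)\in\Z_2^2$, and we divide into cases according to $m=\nu(x)$. When $m\ge1$, $y$ is a unit.

\emph{Case $2\le m\le n-2$.} The matrix $1+2^{n-2-m}\mat{xy}{y^2}{-x^2}{-xy}$ lies in $G_0(2^n)$ and fixes $(x,y)$, and $\chi$ takes a primitive fourth root of unity on it. Hence $\nu(\psi(x,y))\ge1/2$.

\emph{Case $m\ge n-1$.} The two points on the right of (\ref{U}) lie in the $G_0(2^n)$-orbit of $(0,1)$. The right hand side is therefore $(\chi(y)^{-1}+\chi(x+y)^{-1})\psi(0,1)$, which vanishes in $R/2$ because $\chi(x+y)=\pm\chi(y)$. Hence $\nu(\psi(x,y))\ge1-\nu(\alpha)\ge1/2$.

\emph{Case $m=1$.} For a unit $x'$ and $y'\in\Z_2$ we have $\psi(x',y')=\chi(x')\psi(1,0)$. The right hand side of (\ref{U'}) thus vanishes in the same way, so $\nu(\psi(x,y))\ge1-\nu(\beta)=\nu(\alpha)$. On the other hand, (\ref{U}) and the first case give $\nu(\psi(x,y))\ge1/2-\nu(\alpha)$. Hence $\nu(\psi(x,y))\ge1/4$.

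\emph{Case $m=0$.} Since $\psi(\varpi,0)=\psi(1,0)$, equation (\ref{U}) gives $(\alpha-1)\psi(1,0)=\psi(\varpi,1)$. As $\alpha-1$ is a unit, the previous case shows that $\psi(x,y)=\chi(x)\psi(1,0)$ has valuation at least $1/4$.

All values of $\psi$ therefore have valuation at least $1/4$, which is the required contradiction.
\end{proof}

\subsection{Finiteness of Ordinary Forms}

The next argument is a form of Hida's control theorem \cite{Hi1}, applied at $\p$ alone. Infinitely many ordinary forms would produce cohomology in a weight where there is none.

\begin{prop}
\label{hida}
There are only finitely many $n$ for which $\HH_\chi\ne0$ for some $\chi$ of conductor $2^n$.
\end{prop}

\begin{proof}
Let $W=\Sym^2(\Z_2^2)$, $I=G_0(2)$ and $M=\Ht(\Delta,\Q_2/\Z_2(\epsilon))$. We claim that $(M\otimes W)^I$ is finite. For a finite volume hyperbolic 3-manifold, $H^1$ with coefficients in $\Sym^2(\C^2)$ injects into the cohomology of the cusps \cite{MP}. Applying this to $\Gamma(\p^2)$, and using that $\epsilon$ is nontrivial at every cusp, we see that $H^1(\Delta\cap I,W\otimes\Q_2(\epsilon))=0$. The outer terms of the exact sequence
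\begin{equation*}
H^1(\Delta\cap I,W\otimes\Q_2/\Z_2(\epsilon))\longrightarrow(M\otimes W)^I\longrightarrow H^2(I,W/2W)
\end{equation*}
are therefore finite, which proves the claim.

Suppose that $\HH_\chi\ne0$ for $r$ different conductors between $2^7$ and $2^n$. Take the invariants in $L$ of the group of matrices in $G$ which are upper unipotent modulo $2^n$, and let $Y$ be the largest summand on which $U$ is invertible. It is stable under the diagonal torus of $G$, which is topologically generated by $-1$ and $z=\diag(5,5^{-1})$, and $-1$ acts trivially.

By Proposition \ref{ordinary}, the characteristic polynomial of $z$ on $Y$ is divisible by $r$ distinct cyclotomic polynomials of 2-power order. Each of these is even at 25. Hence the kernel $Z$ of $z-25$ on $Y\otimes\Q_2/\Z_2$ has at least $2^r$ elements. It is finite because $z$ has finite order on $Y$, and it embeds in $M$ because $Y$ is saturated in $L$.

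Choose $j\ge n$ with $2^jZ=0$. Let $w=e_2^2\in W$, which is fixed by $\ub(\Z_2)$ and satisfies $zw=25^{-1}w$. For $m\in Z$, the vector $\delta^jm\otimes w$ is fixed by $\ub(\Z_2)$, the diagonal torus and $u(2^j\Z_2)$. By the Iwahori factorisation,
\begin{equation*}
\sum_{i\bmod2^j}u(i)(\delta^jm\otimes w)\in(M\otimes W)^I.
\end{equation*}
In the monomial basis of $W$, the coefficient of $w$ in this vector is $U^jm$. We have therefore embedded $Z$ in $(M\otimes W)^I$, and so $r$ is bounded.
\end{proof}

\subsection{Construction of a Cusp Form}

\begin{lemma}
\label{nonzero}
$\HH^{G_2}\ne0$.
\end{lemma}

\begin{proof}
Identify $SL(2,\Z/4)/{\pm1}$ with the permutations of $\Z/4$ by $s\mapsto(0\,1)$ and $t\mapsto(0\,1\,2\,3)$. Let $T$ be its representation on functions with sum zero. Both $t$ and $\ub(2)=st^{-2}s$ negate the vector $(1,-1,1,-1)$, so the pullback $T_{\pb}$ of $T$ at $\pb$ is $\mathrm{Ind}_{\Delta_0}^\Lambda\epsilon$. By Shapiro's lemma it suffices to show that $H^1(\Lb,T_\p\otimes T_{\pb})\ne0$.

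This module is the space of matrices indexed by $\Z/4\times\Z/4$ whose rows and columns sum to zero. Since $\kappa\equiv3\pmod4$, the action is
\begin{equation*}
(sB)_{i,j}=B_{s(i),s(j)},\qquad(t_1B)_{i,j}=B_{i+2,j+1},\qquad(t_2B)_{i,j}=B_{i+1,j+2}.
\end{equation*}
By (\ref{pres}), the assignment $f(s)=B$, $f(t_1)=f(t_2)=0$ defines a cocycle if and only if
\begin{equation*}
sB=-B,\qquad(1+st+(st)^2)B=0,\qquad t_1B+t_1st_2B=B+st_2^{-1}B.
\end{equation*}
These equations hold for the matrix $B$ below, for which both sides of the last one equal $B'$:
\begin{equation*}
B=\begin{pmatrix}0&-2&1&1\\2&0&-1&-1\\-1&1&0&0\\-1&1&0&0\end{pmatrix},\qquad
B'=\begin{pmatrix}1&-1&1&-1\\2&0&-2&0\\-2&0&2&0\\-1&1&-1&1\end{pmatrix}.
\end{equation*}
The elements $t_1$ and $t_2$ generate all translations of $\Z/4\times\Z/4$, so they have no common nonzero fixed vector in the module. Hence $f$ is not a coboundary.
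\end{proof}

\subsection{Conclusion of Proof}

Let $\tau$ be a constituent of $\HH$ under $SL(2,\Q_2)$. If $\tau$ is supercuspidal, its level is bounded by Theorem \ref{sc} with $d=0$ and $l=2$. Otherwise $\tau$ is a subquotient of the principal series induced from a character $\chi$, whose restriction to $\Z_2^\times$ has some conductor $2^n$. If $n\ge7$ this principal series is irreducible and contains a vector on which $G_0(2^n)$ acts by $\chi$. Proposition \ref{hida} therefore bounds $n$, and (\ref{level}) then bounds the level of $\tau$.

All constituents of $\HH$ thus have bounded level, and $\HH$ has finite length. It is nonzero by Lemma \ref{nonzero}, so we are in case (b) of Theorem \ref{gap}. \qed

\end{document}
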